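# The open r-spin Witten conjecture in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $r\ge2$ we extend Witten's $r$-spin class to a system of chains on the moduli spaces of Riemann surfaces with boundary, in all genera. The system is determined up to homotopy by its behaviour at nodes and by the basic disc counts. We prove that its descendent integrals are given by the Gelfand–Dickey wave function, as Buryak, Clader and Tessler conjectured. The main step is an identity in homology that replaces each boundary circle by an interior marked point. We also obtain a matrix model and a ribbon graph formula.

## 1. Introduction

Fix $r\ge2$. For $0\le a\le r-1$ and $d\ge0$ put
$$
T_{a+1+rd}=\frac{(-r)^d\,t^a_d}{(a+1)(a+1+r)\cdots(a+1+rd)},\qquad x=T_1. \tag{1.1}
$$
Define a differential operator $L$ and a power series $\Phi$ by
$$
\frac{\partial L}{\partial T_m}=[(L^{m/r})_+,L],\qquad \frac{\partial \Phi}{\partial T_m}=(L^{m/r})_+\Phi,\qquad L|_{T_{\ge2}=0}=\partial_x^r-x,\qquad \Phi|_{T_{\ge2}=0}=1. \tag{1.2}
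$$
Witten's $r$-spin conjecture, proved in [FSZ], says that $L$ governs the $r$-spin intersection numbers of closed surfaces.

Buryak, Clader and Tessler [BCT2, BCT3] conjectured an open analogue. It asks for a geometric construction of open $r$-spin intersection numbers in every genus $g\ge1$, whose generating series is the genus $g$ part of $\log\Phi(T_1,\dots,T_r-s,\dots)$. Here $s$ counts boundary marked points, and $g$ is the genus of the doubled surface. We compare normalizations in §5.3.

**Previous results.**

- For $r=2$ and twist $0$, the theory was constructed by Pandharipande, Solomon and Tessler in genus $0$ [PST], and by Solomon and Tessler in all genera (see [T]). It was computed through Tessler's combinatorial formula [T, BT, Bu].
- For all $r$, genus $0$ was constructed and computed in [BCT1, BCT2].
- For all $r$, genus $1$ was constructed and computed by Tessler and Zhao [TZ].

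For $r\ge3$ and $g\ge2$ the numbers had not been defined, because no open virtual class was available. See [TZ, §1] and [GKT, Conjecture 5.11].

**New results.** In §2 we define a *Witten chain*. It is a collection of chains of the expected dimensions on the moduli spaces of bordered surfaces. It satisfies the forgetful boundary condition of [PST, BCT2] at boundary nodes and the splitting rule at interior nodes, and it is normalized on discs. Integrating cotangent line classes over it gives an open potential $F^o$ and a closed potential $F^c$.

**Theorem A.** *Witten chains exist, and any two are homotopic.*

**Theorem B.** *The closed part of a Witten chain is a cycle in $\overline{\mathcal M}_{h,l}$, for every $l\ge1$. It is Poincaré dual to $(-r)^{h-1}$ times Witten's $r$-spin class, normalized as a cohomological field theory.*

**Theorem C.** *For every Witten chain,*
$$
\exp F^o(t,s)=\Phi(T_1,\dots,T_{r-1},T_r-s,T_{r+1},\dots).
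$$

This is the conjectured formula, for all $r$, all genera and all twists, including the Ramond twist $r-1$. In particular our numbers agree with those of [TZ] in genus $1$. For $r=2$ they agree with those of [T], up to the factor $(-2)^{(g+k-1)/2}$ of [BCT3, §3.1], where $k$ is the number of boundary points. In genus $0$, the potential of [BCT2] is $F_0^o(t,s)-F^o_0(t,0)$.

We also compute the numbers for each topological type separately. Replace $s$ by an $N\times N$ matrix $S$, and give a boundary with $k$ marked points the weight $\operatorname{tr}S^k$. Write $[\Lambda^{-1}]_m=\frac1m\operatorname{tr}\Lambda^{-m}$. Let $\langle\,\cdot\,\rangle_\Lambda$ be the generalized Kontsevich integral over a matrix $Y$, recalled in §5.1.

**Theorem D.** *For diagonal $\Lambda$ of any size,*
$$
\exp\Big(F^c+F^o+\frac{\operatorname{tr}S^{r+1}}{r+1}\Big)\Big|_{T=-[\Lambda^{-1}]}=\frac{\langle\det(Y\otimes1-1\otimes S)\rangle_\Lambda}{(\det\Lambda)^N}.
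$$

Its Feynman expansion (Corollary 5.3) is an $r$-spin combinatorial formula, as requested in [T, Open problem 2]. For $r=2$ the corresponding model is Alexandrov's [Al]. Its refinement by the number of boundaries was conjectured in [ABT] and proved in [W].

**The nature of the construction.** Like Witten's class viewed as a cohomological field theory, our chains live on moduli spaces of surfaces without spin structure. We obtain them by filling in prescribed boundaries. We do not realize them as zero loci of sections on the moduli of graded $r$-spin surfaces. The comparisons with earlier open theories above are equalities of intersection numbers, not of chains.

**Sources of ideas.** Characterizing fundamental chains by a master equation goes back to Sen and Zwiebach and to Costello [Co]. Open-closed versions appear in [HVZ, U]. That boundaries can be traded for punctures is the physical picture of Gaiotto and Rastelli [GR]. The integral transform between $\Phi$ and the Baker function appears in [Bu, BY, DW], and matrix models for general $r$ were studied in [AT].

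## 2. Witten chains

### 2.1. Moduli spaces

A *surface* is a stable nodal Riemann surface with possibly empty boundary, as in [Liu] and [T, §2.2]. Its interior and boundary marked points are unordered. It carries the following extra data.

- Each interior marked point has a *twist* $a\in\{0,\dots,r-1\}$. The point is *Ramond* if $a=r-1$ and *NS* otherwise.
- Each interior marked point $z$ has a *frame*: an injective linear map $T_z\Sigma\to\mathbb C^\infty$, up to positive scalars.
- Each interior node has an *angle*: a ray in the tensor product of its two tangent lines.

The *boundaries* of a nodal surface are the oriented boundary circles of its smoothing. We regard a contracted boundary as the circle of tangent rays at the contracted point, oriented clockwise.

The *type* of a connected surface consists of the number $h$ of handles of its smoothing, the numbers $k_1,\dots,k_b$ of marked points on its $b$ boundaries, and the twists $a_1,\dots,a_l$. The surfaces of one type form an orbifold with corners. Without frames, this is the compact space of [HVZ, §2]. The frames form a bundle over it with contractible fibres.

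Surfaces with $(h,b,l)=(0,1,0)$, $(0,1,1)$ and $(0,2,0)$ are called *ghosts*, *pointed discs* and *annuli*, respectively. They may be nodal. Put $k=\sum k_j$, $g=2h+b-1$ and
$$
\delta=\frac{(r+1)(g-1)+k}{r}+\sum_{i=1}^l\Big(1-\frac{a_i}{r}\Big). \tag{2.1}
$$
Both for $b>0$ and for $b=0$, the number $2\delta$ is the real virtual dimension of $r$-spin theory. We extend $\delta$ additively to disconnected surfaces.

Consider the map that forgets one additional, distinguished boundary point. In orbifold charts it is a topological fibre bundle. Its fibre is the union of the boundaries, cut open at the marked points. Indeed, its local model is $(u,v)\mapsto uv$ on $\mathbb R_{\ge0}^2$ at a boundary node, and $(\rho,\theta)\mapsto\rho^2$ at a contracted boundary. Forgetting other marked points induces a map of degree one on each boundary.

### 2.2. Chains

A *chain* is a finite rational combination of oriented, relatively compact subanalytic cells in the coarse moduli space, modulo subdivision. Such chains compute rational homology, push forward under continuous subanalytic maps, and satisfy Stokes' theorem [Ha]. All gluing and forgetful maps below are subanalytic.

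A family is *degenerate* if its image has smaller dimension than its parameter space. **A degenerate family gives the zero chain.**

A sum over finitely many choices, such as labellings, means the transfer map. For a bundle $\pi$ with oriented fibres, $\pi^!c$ is the preimage of $c$, taken in orbifold charts and oriented with the fibre first.

**Lemma 2.1.** *Let $\pi$ be an oriented circle bundle with Euler class $\mathbf e$. If $z$ is a cycle in the base and $\partial y=\pi^!z$, then $\pi_*y$ is a cycle and $\mathbf e\cap[\pi_*y]=-[z]$.*

*Proof.* Let $\bar\pi$ be the associated disc bundle. Then $y-\bar\pi^!z$ is a cycle, and it projects to $\pi_*y$. Its cap product with the Thom class is $-[z]$. The Thom class restricts to $\mathbf e$ on the zero section. ∎

### 2.3. The master equation

Consider possibly disconnected surfaces all of whose components have integral $\delta$. Give a chain the *degree* $\dim-2\delta$. Let $\mathcal A$ be the graded space whose elements of a given degree consist of one chain of that degree for each type. Disjoint union makes $\mathcal A$ a graded commutative algebra. Define two operators of degree $-1$.

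- $\Delta_o$ sums over boundary marked points $p$. It glues $p$ to a new point $y$, which sweeps over all the boundaries.
- $\Delta_c$ sums over unordered pairs of interior marked points whose twists add up to $r-2$. It glues them and sweeps the angle counterclockwise.

In both cases the sweeping parameter comes first in the orientation. Put
$$
Q=\partial-\Delta_o-r\Delta_c .
$$

**Lemma 2.2.** $Q^2=0$.

*Proof.* Performing two sweeps in the opposite order gives the same family with the opposite orientation. Hence $\Delta_o^2$, $\Delta_c^2$ and $\Delta_o\Delta_c+\Delta_c\Delta_o$ vanish. Since a circle has no boundary, $\partial\Delta_c+\Delta_c\partial=0$.

The operator $\partial\Delta_o+\Delta_o\partial$ consists of the endpoint terms, in which $y$ reaches a marked point $q$. Suppose $q\ne p$. Then a disc with three special points is attached at $q$ and at $p$, and its third point $q'$ is marked. The cyclic order $(q,p,q')$ occurs with sign $+$, and $(q,q',p)$ with sign $-$. These terms cancel against those with $p$ and $q$ exchanged. If $q=p$, the two endpoint terms are the same surface with opposite signs. ∎

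Neither gluing operator can act on a closed component without NS points. So we may divide by the ideal of surfaces having such a component, and we do so. Let $\mathfrak g$ be the connected part of the quotient.

**Definition 2.3.** A *Witten chain* is an element $V\in\mathfrak g$ of degree $0$ such that
$$
Q\,e^V=0, \tag{2.2}
$$
and whose zero-dimensional parts on discs have the following total masses:

- $-\frac1{r+1}$ on ghosts with $r+1$ marked points;
- $\frac1{a+1}$ on pointed discs of twist $a$ with $a+1$ boundary marked points.

The masses are the disc numbers $\langle\sigma^{r+1}\rangle_0=-r!$ and $\langle\tau^a_0\sigma^{a+1}\rangle_0=a!$ of [BCT2], for unordered points. The operator $\Delta_o$ expresses the forgetful boundary condition: $p$ is the legal half-node, and $y$ is the illegal half-node, whose position is free. The operator $\Delta_c$ expresses splitting at NS nodes. Its coefficient $r$ is forced by the masses, as the proof of Lemma 3.1 shows.

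### 2.4. Intersection numbers

The frame at an interior point $z$ gives a map to $\mathbb{CP}^\infty$. This map pulls $\mathcal O(1)$ back to the cotangent line at $z$. Let $\omega_z$ be the pullback of the Fubini–Study form representing $c_1(\mathcal O(1))$. Define
$$
F(t,S)=\sum_{\text{types}}\ \prod_{j=1}^b\operatorname{tr}S^{k_j}\int_V\ \prod_z\Big(\sum_{d\ge0}t^{a(z)}_d\,\omega_z^d\Big).
$$
Write $F=F^c+F^o$, where $F^c$ is the part with $b=0$. For $N=1$ write $S=s$.

The coefficients are rational intersection numbers. Label the interior points and push $V$ to $(\mathbb{CP}^\infty)^l$. Every sweep becomes degenerate, so the image is a cycle by (2.2). The integral of $\prod\omega_i^{d_i}$ therefore counts common zeros of sections of the cotangent lines. These sections do not depend on the position of the illegal half-node, as in [PST, T].

By (2.1), the coefficient of each monomial in $t$ is a polynomial in $S$, and
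$$
F^o(0,S)=-\frac{\operatorname{tr}S^{r+1}}{r+1}.
$$

## 3. Existence and uniqueness

For $c,c'\in\mathfrak g$, let $\{c,c'\}$ be the part of $(\Delta_o+r\Delta_c)(cc')$ that joins the two factors. For any $V\in\mathfrak g$ of degree $0$ put
$$
E(V)=e^{-V}Qe^V=QV-\tfrac12\{V,V\},\qquad Q_V=Q-\{V,\cdot\}.
$$
The gluing operators are of second order, so $Q^2=0$ gives
$$
Q_VE(V)=0,\qquad Q_V^2=\{E(V),\cdot\}. \tag{3.1}
$$

Call the boundaries and interior marked points *holes*, and let $n=b+l$ be their number. Define the *level* to be $w=3h+n$. Level $1$ consists of ghosts. Level $2$ consists of pointed discs and annuli.

Gluing a connected surface to itself changes $(h,n)$ to $(h,n+1)$, $(h+1,n-1)$ or $(h+1,n-2)$, so it raises the level. Joining surfaces of levels $w$ and $w'$ gives level $w+w'-1$ at a boundary node, and $w+w'-2$ at an interior node. Thus gluing never lowers the level. It preserves the level only when a ghost is attached at a boundary node or a pointed disc at an interior node.

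### 3.1. Discs and annuli

**Lemma 3.1.** *The equation $E(V)=0$ can be solved in levels $1$ and $2$ with the prescribed masses.*

*Proof.* Treat ghosts, then pointed discs, then annuli, each in order of increasing $k$. The types with $\delta=0$ are exactly those with prescribed masses, and they impose no equation.

At each other step, (3.1) shows that the error is a $\partial$-cycle of dimension $2\delta-1$. We must show that it bounds. The spaces of ghosts, of pointed discs, and of annuli with an unmarked boundary have the rational homology of a point. The remaining spaces of annuli have the rational homology of a circle. So the only possible obstruction is on annuli with $\delta=1$, that is, with $k_1+k_2=r$ and $k_1,k_2\ge1$.

Up to an overall sign, the obstruction is the sum of two cycles. One is $\Delta_o$ applied to the zero-dimensional chain of ghosts. The other is $r\Delta_c$ applied to pairs of pointed discs. Their classes depend only on the masses, so we may take these discs to be smooth.

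Sum over choices of one marked point on each boundary, and forget the other points. This operation is injective on $H_1$. It reduces the question to a winding number in the space of annuli with one marked point on each boundary. Write such an annulus as $zz'=t$ with $|z|,|z'|\le1$ and marked points $z=1$, $z'=1$. Increasing $\arg t$ moves the second point, relative to the first, along the orientation of the first boundary. Call this direction positive.

Let $\epsilon\in\{1,2\}$ be the number of orderings of $\{k_1,k_2\}$. The cycle made of pointed discs has winding number
$$
\frac r2\cdot\epsilon\cdot\frac{k_1k_2}{k_1k_2}=\frac{r\epsilon}{2}.
$$

The other cycle lies on the circle of annuli with a boundary node. A general point of that circle is a disc with points $p,q,y,q'$ in cyclic order, with $p$ glued to $y$. As $y$ runs from $q$ to $q'$, the circle is traversed once. The direction is positive: on a strip with ends $p$ and $y$, the point $q'$ slides forward past $q$.

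We read off the multiplicity at the start of this path, where $y$ is just after $q$. There are $r+1$ choices of $p$. For each ordering $(k_1,k_2)$, the point $q$ is the $k_1$-th point after $p$, and there are $k_2$ choices of $q'$. The winding number is therefore
$$
-\frac{r+1}{r+1}\sum_{\text{orderings}}k_2=-\frac{r\epsilon}{2}.
$$
The two contributions cancel. ∎

### 3.2. The higher obstructions vanish

Fix a solution in levels $1$ and $2$. On the part $\mathfrak g_w$ of level $w\ge3$, let $D$ be the level-preserving part of $Q_V$. By (3.1), $D^2=0$.

**Proposition 3.2.** *The complex $(\mathfrak g_w,D)$ is acyclic.*

*Proof.* We use the standard fact that a complex with a complete, exhaustive filtration is acyclic if one page of its spectral sequence vanishes.

*Step 1: reduction to one hole.* Besides $\partial$, the operator $D$ has one term for each non-Ramond hole. At a boundary it attaches a ghost. At an NS point it attaches a pointed disc, turning the point into a boundary. Each term strictly increases the number of boundary marked points at that hole.

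There is at least one non-Ramond hole. Label these holes. It suffices to treat the labelled complex, since $\mathfrak g_w$ is a direct summand of it. Filter by the number of boundary marked points on the holes other than hole $1$.

The graded pieces are products of complexes $\prod_{j\ge0}C_*(X_j)$, in which $h$ and the data of the other holes are fixed and gluing takes place only at hole $1$. Integrality of $\delta$ singles out one $a\in\{-1,0,\dots,r-2\}$ with the following properties.

- In $X_0$, hole $1$ is an interior point of twist $a$ if $a\ge0$, and an unmarked boundary if $a=-1$.
- In $X_j$ with $j\ge1$, it is a boundary with $jr-1-a$ marked points.

*Step 2: shrinking the hole.* If hole $1$ is a boundary, let $X_j'\subset X_j$ be the face on which it becomes a contracted boundary once its marked points are forgotten. Otherwise put $X_0'=X_0$. The chains on the spaces $X'_j$ form a subcomplex.

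Each inclusion $X_j'\subset X_j$ is a rational homology equivalence. To see this when the two spaces differ, remove all other faces, which changes neither homotopy type. Since $2h-2+n>0$, we can use Fenchel–Nielsen coordinates. They present the remaining pair as
$$
(\mathcal T\times\{0\})/\Gamma\ \subset\ (\mathcal T\times[0,\infty))/\Gamma .
$$
Here $\mathcal T$ is contractible, $\Gamma$ is the mapping class group, and the last coordinate is the length of hole $1$. Both quotients compute $H_*(\Gamma;\mathbb Q)$. Filtering by $j$, we may therefore replace $X_j$ by $X'_j$.

*Step 3: a local computation.* Let $B$ be the compact orbifold of surfaces without frames in which hole $1$ is an interior point. Each $X'_j$ is a bundle over $B$, and the gluing operations preserve the projection to $B$.

Ignoring the contractible spaces of frames, the fibre is a point for $j=0$. For $j\ge1$ it is the compactified space of $jr-1-a$ unordered points on a circle. The sum of the arguments of these points is a homotopy equivalence from the fibre to $S^1$. Points on a bubble are counted at its point of attachment. The structure groups act by rotations, hence trivially on the homology of the fibres.

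Cover $B$ by finitely many open sets whose nonempty intersections are quotients of contractible orbifold charts. By Mayer–Vietoris, it suffices to prove acyclicity over one such set $U$. Filter by $j$. The first page consists of
$$
H_0(X_j'|_U)=\mathbb Q\quad(j\ge0),\qquad H_1(X_j'|_U)=\mathbb Q\quad(j\ge1).
$$
We claim that each differential $H_0(X_j'|_U)\to H_1(X'_{j+1}|_U)$ is nonzero.

If hole $1$ is an interior point, we attach a pointed disc of nonzero mass and rotate it once. The sum of the arguments then has nonzero winding number.

If hole $1$ is a boundary, we attach the zero-dimensional ghost, in two ways. When a marked point of the surface sweeps over the ghost, the sum of the arguments is constant. When the ghost sweeps around the hole, its $r$ remaining points go around once. The total winding number is $\pm r$.

This proves the claim, so the second page vanishes. ∎

*Proof of Theorem A.* Start with Lemma 3.1. Suppose $E(V)$ vanishes below level $w\ge3$. By (3.1), its component $E_w$ is a $D$-cycle. So $E_w=-Dc$ for some $c\in\mathfrak g_w$ of degree $0$. Replacing $V$ by $V+c$ kills $E_w$ and does not affect lower levels. Induction gives a Witten chain.

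A *homotopy* is a solution with coefficients in $\mathbb Q[\theta,d\theta]$, with differential $Q+d$, that restricts to two given solutions at $\theta=0,1$. Construct it by the same induction, choosing any interpolation at each step. The error has coefficients in the ideal $I$ of forms vanishing at both endpoints. The cohomology of $I$ is spanned by $d\theta$.

In levels $1$ and $2$ the obstruction therefore lies in $H_{2\delta}$ of the relevant space. This group vanishes for $\delta>0$. For $\delta=0$ the obstruction is the difference of the masses, which is zero, and the masses are constant along the homotopy.

In higher levels, filter first by the degree in $d\theta$. The proof of Proposition 3.2 then applies with coefficients in $I$, since its final differential depends only on the masses. So the error can always be corrected. ∎

## 4. Boundaries become marked points

Let $V$ be any Witten chain. We turn its open part into cycles by gluing boundary marked points in pairs, and then compute the classes of these cycles.

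Fix $h$, $b$ and twists $\mathbf a=(a_1,\dots,a_l)$ with $2h-2+b+l>0$. Let $\mathcal N_{h,b}(\mathbf a)$ be the space of connected surfaces with these data, with labelled holes, no boundary marked points and **no angles**. We also allow $(h,b,l)=(0,1,1)$, where the space of framed pointed discs is $\mathbb{CP}^\infty$. For $b\ge1$, let
$$
\pi:\mathcal C\to\mathcal N_{h,b}(\mathbf a)
$$
be the circle bundle whose fibre is boundary $1$.

A *diagram* on a possibly disconnected surface is a set of disjoint pairs of boundary marked points. Gluing the pairs must give a connected surface with data $(h,b,\mathbf a)$, and the diagram includes a labelling of the holes of that surface. The components before gluing are the *vertices*.

Paired points are *active*, and the other boundary marked points are *passive*. A vertex is *bad* if it is a ghost with at most two active points. A diagram is *admissible* if it has no bad vertex.

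The *weight* of a diagram is a product. A passive point on boundary $j$ of the glued surface contributes $\lambda_j$. A pair contributes $P(\lambda_i,\lambda_j)$, where $i,j$ are the boundaries passing through its node and
$$
P(\lambda,\mu)=\frac{\lambda-\mu}{\lambda^r-\mu^r},\qquad P(\lambda,\lambda)=\frac1{r\lambda^{r-1}} .
$$

Take the weighted sum over all admissible diagrams on $e^V$. Glue the pairs, forget the passive points and the angles, and stabilize. This gives a chain $Z=Z_{h,b}(\mathbf a)$ on $\mathcal N_{h,b}(\mathbf a)$ with coefficients in $\mathbb Q(\lambda_1,\dots,\lambda_b)$. Admissibility bounds the numbers of vertices and pairs in terms of $2h-2+b+l$. By (2.1), the sum is therefore finite in each dimension.

A *rooted* diagram has, in addition, one unpaired active point of weight $1$ on boundary $1$. Keeping this root, the same construction gives a chain $Z^*$ on $\mathcal C$.

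Finally, let $\iota$ denote any map that turns interior marked points into contracted boundaries.

**Lemma 4.1.** *The chain $Z$ is a cycle. For $b\ge1$ we have $\pi_*Z^*=\partial Z/\partial\lambda_1$ and*
$$
\partial Z^*=-r\,\pi^!\Big(\lambda_1^{r-1}Z+\sum_{c=0}^{r-2}\lambda_1^{r-2-c}\,\iota_*Z_{h,b-1}(c,\mathbf a)\Big). \tag{4.1}
$$
*Here $Z_{h,b-1}$ has variables $\lambda_2,\dots,\lambda_b$, and its point of twist $c$ becomes boundary $1$. The sum over $c$ is absent for $(h,b,l)=(0,1,1)$.*

*Proof.* We use two observations. First, singling out one vertex of $e^V$ gives $Ve^V$. Second, if stabilization contracts a ghost vertex, only its zero-dimensional part can contribute. Summing that part over ordered choices of two active points, with the two arcs between them on boundaries $i$ and $j$, gives the factor
$$
-\sum_{m=0}^{r-1}\lambda_i^m\lambda_j^{r-1-m}=-\frac1{P(\lambda_i,\lambda_j)} . \tag{4.2}
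$$

*The derivative.* Forget the root. If no vertex becomes bad, we obtain an admissible diagram with a chosen passive point on boundary $1$. These terms differentiate the weights of the passive points.

Otherwise the root lies on a ghost with exactly two other active points. These are paired with points of other vertices, since the annulus type is excluded. The ghost is contracted and its two pairs fuse into one. By (4.2), the total factor is
$$
P\cdot\partial_{\lambda_1}(-1/P)\cdot P=\partial_{\lambda_1}P .
$$
These terms differentiate the weights of the pairs. Hence $\pi_*Z^*=\partial Z/\partial\lambda_1$.

The sum over diagrams commutes with $\partial$. By (2.2), the chains $\partial Z$ and $\partial Z^*$ are therefore the sums over diagrams on $(\Delta_o+r\Delta_c)e^V$.

*The terms from $\Delta_o$.* Here a marked point $p$ of a component $v$ of $e^V$ is glued to a point $y$ sweeping over a component $v'$. Count $p$ as active. Admissibility refers to the components after this gluing.

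If $v'$ is bad, the term is degenerate. Indeed, once its passive points are forgotten, $v'$ has at most three special points including $y$, so the result is constant along each arc swept by $y$. If $v'$ is not bad, the glued component is not bad either. So we may sum over exactly those terms in which $v'$ is not bad and no component other than $v$ is bad. There are four cases.

1. The component $v$ is not bad.
2. It is bad, and $p$ is its only active point. Then $v$ is contracted and $y$ is forgotten, so the term is degenerate.
3. It is bad, and its other active point is paired with a point $p'$. Contracting $v$ gives a term of case 1, with $p'$ in place of $p$. By (4.2), the extra factor is $(-1/P)\cdot P=-1$. So cases 1 and 3 cancel.
4. It is bad, and its other active point is the root. Contracting $v$ leaves an admissible unrooted diagram, with the root sweeping over boundary $1$. By (4.2), these terms add up to $-r\lambda_1^{r-1}\pi^!Z$.

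*The terms from $\Delta_c$.* No ghost takes part in this gluing or results from it, so admissibility is unaffected. In $\mathcal N_{h,b}(\mathbf a)$ the swept angle is forgotten, so all these terms are degenerate. Case 4 does not occur without a root. Hence $\partial Z=0$.

In $\mathcal C$, the image can depend on the angle only if the node cuts off a disc that contains boundary $1$ and no other hole. The diagram on that side is a tree consisting of one pointed disc and some ghosts. If there were a ghost, some leaf would be a ghost. It would have at most two active points, which is not allowed. So that side is a single pointed disc, of some twist $r-2-c$, carrying the root.

The other side sums to $Z_{h,b-1}(c,\mathbf a)$. The image lies in the circle bundle over $\iota_*Z_{h,b-1}(c,\mathbf a)$, so only the zero-dimensional pointed disc contributes. Its mass cancels the number of choices of the root, leaving $\lambda_1^{r-2-c}$.

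As the angle increases, the root turns counterclockwise around the contracted point. This is opposite to the boundary orientation. With the coefficient $r$ of $\Delta_c$, we obtain the remaining terms of (4.1). ∎

Write $V_h(\mathbf a)$ for the cycle $Z_{h,0}(\mathbf a)$, pushed to $\overline{\mathcal M}_{h,l}$. This is the *closed part* of $V$ in Theorem B. Put
$$
\beta_c(\lambda,\psi)=-\sum_{d\ge0}\psi^d\Big(\frac{1}{r\lambda^{r-1}}\frac{\partial}{\partial\lambda}\Big)^d\lambda^{-c-1}.
$$

**Theorem 4.2 (open-closed duality).** *If $2h-2+b+l>0$, then*
$$
[Z_{h,b}(\mathbf a)]=\iota_*\sum_{c_1,\dots,c_b=0}^{r-2}\ \prod_{j=1}^b\beta_{c_j}(\lambda_j,\psi_j)\cap[V_h(c_1,\dots,c_b,\mathbf a)].
$$
*For the pointed disc,*
$$
\sum_{a,d}t^a_d\int_{Z_{0,1}(a)}\omega^d=\xi(T,\lambda),\qquad\text{where }\ \xi(T,\lambda)=\sum_{m\ge1}T_m\lambda^m .
$$

*Proof.* Let $\mathbf e$ be the Euler class of $\mathcal C$. Lemmas 2.1 and 4.1 give
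$$
\Big(1-\frac{\mathbf e}{r\lambda_1^{r-1}}\frac{\partial}{\partial\lambda_1}\Big)[Z]=-\sum_{c=0}^{r-2}\lambda_1^{-c-1}\iota_*[Z_{h,b-1}(c,\mathbf a)].
$$
In the stable case $\mathbf e$ is nilpotent, so a geometric series inverts the operator on the left. A contracted boundary is the clockwise circle of tangent rays, so $\iota^*\mathbf e=\psi_1$. Induction on $b$ proves the first formula.

For the pointed disc the right side is zero. The boundary is now the counterclockwise circle of tangent rays at the interior point, so $\mathbf e=-[\omega]$. The monomials $f_d(\lambda)=\int_Z\omega^d$ therefore satisfy
$$
f_{d+1}'=-r\lambda^{r-1}f_d,\qquad f_0=\frac{\lambda^{a+1}}{a+1}.
$$
Comparison with (1.1) gives the second formula. ∎

## 5. The potential

### 5.1. The generalized Kontsevich integral

Let $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_N)$, and let $f$ be a conjugation-invariant polynomial. Consider the integral
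$$
\int f(Y)\exp\operatorname{tr}\Big(\Lambda^rY-\frac{Y^{r+1}}{r+1}\Big)\,dY
$$
over positive Hermitian matrices. Let $\langle f\rangle_\Lambda$ be its asymptotic expansion at the critical point $Y=\Lambda$, divided by the exponential of the critical value and by the Gaussian integral.

Concretely, put $Y=\Lambda+X$ and apply Wick's theorem. The propagator is $\langle X_{ij}X_{ji}\rangle=P(\lambda_i,\lambda_j)$. The interaction consists of the terms of order at least $3$ in $X$ of $-\operatorname{tr}(\Lambda+X)^{r+1}/(r+1)$. We need three standard properties; compare [Ko, §4].

**(a)** If $f$ is homogeneous, then $\langle f\rangle_\Lambda$ is $f(\Lambda)$ plus terms of lower degree. In particular, $f\mapsto\langle f\rangle_\Lambda$ is injective.

**(b)** By integration by parts, the image of this map is stable under multiplication by $\operatorname{tr}\Lambda^{rm}$, for $m\geq1$. For $N=1$,
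$$
\lambda^r\langle f(s)\rangle_\lambda=\langle(s^r-\partial_s)f\rangle_\lambda .
$$

**(c)** Let $\operatorname{Van}(y)=\prod_{i<j}(y_i-y_j)$. The Harish-Chandra–Itzykson–Zuber formula gives
$$
\operatorname{Van}(\lambda)\,\langle f\rangle_\Lambda=\big(\langle\cdot\rangle_{\lambda_1}\otimes\dots\otimes\langle\cdot\rangle_{\lambda_N}\big)\big(\operatorname{Van}(y)f(y)\big).
$$

### 5.2. The open-closed formula

Put
$$
\tau(T)=\exp F^c,\qquad G(T,S)=\exp\Big(F^o+\frac{\operatorname{tr}S^{r+1}}{r+1}\Big).
$$
Then $G$ is a power series in $T$ whose coefficients are invariant polynomials in $S$.

**Proposition 5.1.** *The series $\tau$ does not depend on $T_r,T_{2r},\dots$, and*
$$
\langle G(T,\cdot)\rangle_\Lambda=e^{\operatorname{tr}\xi(T,\Lambda)}\,\frac{\tau(T-[\Lambda^{-1}])}{\tau(T)}. \tag{5.1}
$$

*Proof.* Expand the left side by Wick's theorem. Factors $X$ correspond to active points and factors $\Lambda$ to passive points. Index loops correspond to boundaries. The interaction terms correspond to ghosts that are not bad.

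The forms $\omega_z$ are unchanged by gluing and forgetting boundary points. So the integral over a diagram is the product of the integrals over its vertices. Consequently
$$
\log\langle G\rangle_\Lambda=\sum_{h,l\ge0,\ b\ge1}\frac1{b!\,l!}\sum_{\mathbf a}\ \sum_{i_1,\dots,i_b}\ \int_{Z_{h,b}(\mathbf a)}\prod_{p=1}^l\Big(\sum_dt_d^{a_p}\omega_p^d\Big)\bigg|_{\lambda_j\mapsto\lambda_{i_j}} .
$$
The types $(0,1,0)$ and $(0,2,0)$ do not contribute. Indeed, without interior points only zero-dimensional ghosts contribute, and a graph with all valences at least $3$ has at least two independent loops.

Now apply Theorem 4.2. The pointed disc gives $\operatorname{tr}\xi(T,\Lambda)$. By (1.1), adding the coefficient of $\psi^d$ in $\beta_c(\lambda,\psi)$ to $t^c_d$ amounts to adding $-\lambda^{-m}/m$ to $T_m$, where $m=c+1+rd$. Taylor's formula then gives (5.1) with $[\Lambda^{-1}]$ replaced by $[\Lambda^{-1}]'$, which shifts only the $T_m$ with $r\nmid m$.

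It remains to show that $\tau$ is independent of $T_R=(T_r,T_{2r},\dots)$. Set all the other variables to zero. Closed surfaces without NS points were discarded, so $\tau(T_R)=1$. Thus
$$
\tau(T_R-[\Lambda^{-1}]')=e^{-\operatorname{tr}\xi(T_R,\Lambda)}\langle G(T_R,\cdot)\rangle_\Lambda .
$$
By (b), the right side equals $\langle H\rangle_\Lambda$ for a power series $H$ in $T_R$ with invariant polynomial coefficients. The left side is $1$ plus terms of negative degree in $\Lambda$. By (a), $H=1$.

So the left side does not depend on $T_R$. This holds for every $N$. Since any finite set of power sums is algebraically independent for large $N$, the series $\tau$ does not depend on $T_R$. ∎

**Proposition 5.2.** *The series $\tau$ is a tau-function of the solution $L$ of (1.2). Its Baker function*
$$
\Psi(T,\lambda)=e^{\xi(T,\lambda)}\frac{\tau(T-[\lambda^{-1}])}{\tau(T)}
$$
*satisfies $\Psi|_{T_{\ge2}=0}=\langle e^{xs}\rangle_\lambda$.*

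*Proof.* Put $T=0$ in (5.1) and use (c). This gives
$$
\tau(-[\Lambda^{-1}])=\frac{\det\big(\langle s^{N-i}\rangle_{\lambda_j}\big)_{i,j=1}^N}{\operatorname{Van}(\lambda)} .
$$
This is Sato's formula for the KP tau-function of the space $\mathcal W$ spanned by the series $\langle s^i\rangle_\lambda=\lambda^i+\cdots$, for $i\ge0$. The function $\Psi$ is the unique series of the form $e^{\xi}(1+O(\lambda^{-1}))$ whose Taylor coefficients in $T$ lie in $\mathcal W$. See [SW] and [Ko, §4].

Since $\tau$ does not depend on $T_R$, it defines a Gelfand–Dickey solution $\tilde L$, with
$$
\tilde L\Psi=\lambda^r\Psi,\qquad \partial_{T_m}\Psi=(\tilde L^{m/r})_+\Psi. \tag{5.2}
$$

For $N=1$ and $m\ge1$, the series $\langle X^m\rangle_\lambda$ has degree at most $m-(r+1)\lceil m/2\rceil<0$. Hence $\langle e^{xs}\rangle_\lambda=e^{x\lambda}(1+O(\lambda^{-1}))$. Its Taylor coefficients lie in $\mathcal W$, so it equals $\Psi|_{T_{\ge2}=0}$.

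By (b), $(\partial_x^r-x)\langle e^{xs}\rangle_\lambda=\lambda^r\langle e^{xs}\rangle_\lambda$. Therefore $\tilde L|_{T_{\ge2}=0}=\partial_x^r-x$, and $\tilde L=L$. ∎

### 5.3. Proof of Theorem C

For $N=1$, equation (5.1) reads $\langle G\rangle_\lambda=\Psi$. By injectivity and (b), equations (5.2) and Proposition 5.2 give
$$
\partial_{T_m}G=(L^{m/r})_+G,\qquad LG=(s^r-\partial_s)G,\qquad G|_{T_{\ge2}=0}=e^{xs}.
$$
The first and third equations show that $G|_{s=0}=\Phi$. Since $e^{F^o}=e^{-s^{r+1}/(r+1)}G$, the first and second give
$$
\partial_se^{F^o}=-Le^{F^o}=-\partial_{T_r}e^{F^o}.
$$
Hence $e^{F^o}=\Phi(T_1,\dots,T_r-s,\dots)$. ∎

**Comparison with [BCT3, Conjecture 1].** That paper uses a genus parameter $\varepsilon$ and the initial condition $\partial_x^r+\varepsilon^{-r}rx$. Denote its times and its operator by $T'_m$ and $L'$. Put
$$
\varepsilon=\sqrt{-r},\qquad \gamma=(-r)^{3/(2r+2)},\qquad T_m=\varepsilon^{-1}\gamma^mT'_m,\qquad L=(\varepsilon/\gamma)^rL'.
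$$
Its equations become (1.2). Its change of variables, followed by its substitution
$$
t^{r-1}_d\mapsto\frac{t_d^{r-1}-\delta_{d,0}\,rs}{\sqrt{-r}},
$$
becomes (1.1) with $T_r$ replaced by $T_r-s$. Its expansion $\log\Phi=\sum\varepsilon^{g-1}\phi_g$ supplies the conjectured factors $(-r)^{(g-1)/2}$.

Each monomial determines its genus, by (2.1) on our side and by [BCT3, §3.2] on the other. So Theorem C gives the conjectured equality in each genus separately.

### 5.4. Proof of Theorem D

Apply (5.1) to an $N\times N$ matrix $M=\operatorname{diag}(\mu_j)$, and put $T=-[\Lambda^{-1}]$. Then $e^{\operatorname{tr}\xi(T,M)}=\prod_{i,j}(1-\mu_j/\lambda_i)$, and therefore
$$
\tau(T)\,\langle G\rangle_M=\frac{\prod_{i,j}(\lambda_i-\mu_j)}{(\det\Lambda)^N}\,\langle1\rangle_{\Lambda\oplus M}.
$$
Apply (c) to $\Lambda\oplus M$, and use
$$
\operatorname{Van}(y,s)=\operatorname{Van}(y)\operatorname{Van}(s)\prod_{i,j}(y_i-s_j).
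$$
The right side becomes
$$
(\det\Lambda)^{-N}\big\langle\langle\det(Y\otimes1-1\otimes S)\rangle_\Lambda\big\rangle_M,
$$
where the outer integral is over $S$. Injectivity of $\langle\cdot\rangle_M$, in each degree in $\Lambda$, proves the theorem. ∎

A *ribbon graph with boundary* is a graph in a compact connected oriented surface that contains the boundary and cuts the surface into discs, its faces. The boundary may be empty. Interior vertices have valence at least $3$, boundary vertices have valence $2$ or $3$, and every boundary circle contains a vertex.

**Corollary 5.3.** *At $T=-[\Lambda^{-1}]$, the series $F^c+F^o(t,s)+s^{r+1}/(r+1)$ is the sum over ribbon graphs with boundary, with faces coloured by the indices of $\Lambda$, of $1/|\mathrm{Aut}|$ times the product of the following factors.*

| Part of the graph | Factor |
|---|---|
| interior edge between faces $i,j$ | $P(\lambda_i,\lambda_j)$ |
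| interior vertex with corners in faces $i_1,\dots,i_m$ | $-\mathsf h_{r+1-m}(\lambda_{i_1},\dots,\lambda_{i_m})$ |
| boundary edge of face $i$ | $1/\lambda_i$ |
| bivalent boundary vertex | $s$ |
| trivalent boundary vertex | $-1$ |
| boundary circle | $-1$ |

*Here $\mathsf h_j$ is the complete symmetric polynomial of degree $j$, and $\mathsf h_j=0$ for $j<0$.*

*Proof.* Apply Wick's theorem to Theorem D with $N=1$, using
$$
\log\frac{\det(\Lambda+X-s)}{\det\Lambda}=-\sum_{m\ge1}\frac1m\operatorname{tr}\big(\Lambda^{-1}(s-X)\big)^m .\qquad∎
$$

## 6. The closed part is Witten's class

For NS twists, let $\Omega_{h,l}(\mathbf a)$ be $(-r)^{1-h}$ times the Poincaré dual of $V_h(\mathbf a)$. By (2.1), it has the same degree as Witten's class.

We first supply classes for $l=0$ and $h\ge2$. If $\delta$ is not an integer, take zero. Otherwise readmit closed unmarked surfaces to the master equation. By (3.1), the error on them is a cycle of dimension $2\delta-1\ge4h-3$, in a space homotopy equivalent to $\mathcal M_h$. The rational homology of $\mathcal M_h$ vanishes above dimension $4h-5$ [Hr]. So the equation can be solved there too, and this defines $\Omega_{h,0}$.

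**Lemma 6.1.** *The classes $\Omega$ satisfy the splitting axioms of a cohomological field theory, with pairing $\eta_{aa'}=\delta_{a+a',r-2}$.*

*Proof.* Let $q:\mathcal D\to\overline{\mathcal M}_{h,l}$ be a gluing map. Let $c$ be the cycle on $\mathcal D$ given by the closed parts of $V$, summed over twists $a+a'=r-2$ at the node. Let $\pi:\mathcal S\to\mathcal D$ be the bundle of angles.

Pull $V_h(\mathbf a)$ back to an immersed tubular neighbourhood of $\mathcal D$. It lifts to a Borel–Moore chain on the real blow-up $[0,1)\times\mathcal S$. By (2.2), the boundary of this lift is $r\pi^!c$, since sweeps at other nodes are degenerate.

The chain $-r\,[0,1)\times\pi^!c$ has the same boundary, and $[0,1)\times\mathcal S$ has no Borel–Moore homology. So, in the tubular neighbourhood, $V_h(\mathbf a)$ is homologous to $-r$ times the preimage of $c$. Hence $q^![V_h(\mathbf a)]=-r[c]$. The normalization $(-r)^{1-h}$ absorbs the factor $-r$, for both separating and nonseparating nodes. ∎

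*Proof of Theorem B.* First suppose that all twists are NS. Let $F_h$ be the genus $h$ potential of Witten's class. By [FSZ], in the form given in [BCT3, §2] and rescaled as in §5.3, the series $\exp\sum_h(-r)^{h-1}F_h$ is a tau-function of $L$. By Proposition 5.2, so is $\exp F^c$. The logarithms of two tau-functions of one solution differ by an affine function. So $\Omega$ and Witten's class have the same genus zero primary potential.

Shift both theories by a vector $v$ of the state space. For degree reasons the shifted classes are polynomial in $v$, and both shifted theories are homogeneous for the same Euler field. Their common Frobenius manifold is that of type $A_{r-1}$, so they are semisimple for generic $v$; see [PPZ].

We use Teleman's theorem [Te] in the following form [CGG, Theorem 3.13 and Proposition 3.15]. A homogeneous semisimple cohomological field theory, not assumed to have a flat unit, is determined for all $l\ge1$ by its Frobenius manifold and Euler field. The two shifted theories therefore agree for generic $v$, and hence at $v=0$.

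Now suppose that some twist is Ramond. Witten's class vanishes, and we must show that $[V_h(\mathbf a)]=0$. We repeat the argument of Proposition 5.1 in homology. Let $\mathbf a'$ be the nonempty list of Ramond twists, and let $b$ be the number of NS points. If $b=0$, the chain is zero by convention. Otherwise consider the formula of Theorem 4.2 for $[Z_{h,b}(\mathbf a')]$. We need a Witten chain for which the Ramond insertions are explicit, and we construct one as follows.

For $m\ge1$, let $R_m$ be a chain of dimension $2m-2$ on the space of pointed discs of twist $r-1$ with $m$ unordered boundary points. Choose $R_1$ of mass $-1/r$, and choose the others inductively so that
$$
\partial R_{m+1}=\mathsf U R_m ,
$$
where $\mathsf U$ adds one boundary marked point and sweeps it. This is possible for the following reason. For unordered points the endpoint terms of $\mathsf U$ cancel, so $\mathsf U$ anticommutes with $\partial$. Also $\mathsf U^2=0$, as in Lemma 2.2. So $\mathsf UR_m$ is a cycle of odd dimension in a rationally acyclic space.

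Let $\mathsf R$ be the operator that attaches $R_m$ along all $m$ of its boundary points to distinct boundary marked points of a surface, summed over all choices and all $m$. It has degree $0$, and it commutes with $\Delta_c$ because Ramond points cannot be glued. The commutator $[\Delta_o,\mathsf R]$ consists of the terms in which a further marked point sweeps over the attached disc. It therefore attaches $\sum_m\mathsf UR_m$, and so equals $[\partial,\mathsf R]$. Thus $[Q,\mathsf R]=0$.

Let $V^{\mathrm{NS}}$ be the part of $V$ without Ramond points, and put
$$
V'=\log\big(e^{\mathsf R}e^{V^{\mathrm{NS}}}\big).
$$
This is a connected chain satisfying (2.2). Its mass on pointed discs of twist $r-1$ with $r$ boundary points is $(-\frac1r)(r+1)(-\frac1{r+1})=\frac1r$. So $V'$ is a Witten chain. By construction it vanishes on closed surfaces with a Ramond point, so for $V'$ both sides of the formula for $[Z_{h,b}(\mathbf a')]$ are zero.

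By Theorem A, $V$ and $V'$ are homotopic. After the angles are forgotten, the closed part of a homotopy is a homology between the closed parts. Hence $[V_h(\mathbf a)]=[V'_h(\mathbf a)]=0$. ∎
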